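\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\def\R{{\mathbb R}}
\def\H{{\mathbb H}}
\def\HH{{\mathcal H}}
\def\A{{\mathcal A}}
\def\I{{\mathcal I}}
\def\eps{\varepsilon}
\def\hi{{\mathrm{hi}}}
\def\lo{{\mathrm{lo}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Energy-critical NLS on symmetric spaces]{Scattering for energy-critical Schr\"odinger equations on symmetric spaces, with data of infinite mass and energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global well-posedness and scattering for the defocusing energy-critical Schr\"odinger equation on all non-flat simply connected symmetric spaces of nonpositive curvature, of any rank and any dimension $d\geq3$. The bounds are independent of the mass: at low frequencies we only require $L^{s/2}\phi\in L^2$, where $L$ is the Laplacian shifted to the bottom of its spectrum. We treat $s=1$ in all dimensions, and all $s<3/2$ if $d\leq6$. On $\H^3$ this range is optimal.
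\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns large solutions of the defocusing energy-critical initial-value problem
\begin{equation}\label{NLS}
(i\partial_t+\Delta)u=|u|^au,\qquad u(0)=\phi,\qquad a=4/(d-2),
\end{equation}
on a noncompact Riemannian manifold $M$ of dimension $d\geq3$. On $\R^d$ all solutions with data in $\dot H^1$ are global and scatter. After the work of Bourgain \cite{B} on radial data, this was proved by Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT} for $d=3$, and by Ryckman--Visan \cite{RV} and Visan \cite{V} for $d\geq4$.

Ionescu--Pausader--Staffilani \cite{IPS} combined \cite{CKSTT} with the method of Kenig--Merle \cite{KM} to prove global well-posedness and scattering on the hyperbolic space $\H^3$, for data in $H^1$. Zhang--Zheng--Zheng \cite{ZZZ} recently extended their theorem to $\H^d$, $d\geq4$. These are the closest earlier results. On general symmetric spaces of noncompact type, Anker--Meda--Pierfelice--Vallarino--Zhang \cite{AMPVZ} proved dispersive estimates, and deduced scattering for \eqref{NLS} with small data in $H^1$.

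We enlarge both the class of manifolds and the class of data. Let $\rho^2$ be the bottom of the spectrum of $-\Delta$, and let $L=-\Delta-\rho^2$. For $s\geq1$ we define
\begin{equation}\label{Hs}
\|f\|_{\HH^s}=\|\mu_s(L)f\|_{L^2},\qquad \mu_s(\lambda)=\min(\lambda^{s/2},\lambda^{1/2}),
\end{equation}
and we let $\HH^s$ be the completion of $H^1$ in this norm. These spaces increase with $s$, and embed in $L^q$, $q=2d/(d-2)$, if $s<3/2$ (Lemma \ref{low}). The space $\HH^1$ is the analogue of $\dot H^1(\R^d)$. It is the natural domain of the renormalized energy
\begin{equation}\label{energy}
E(f)=\frac12\int_M\big(|\nabla f|^2-\rho^2|f|^2\big)+\frac1q\int_M|f|^q,
\end{equation}
and it contains functions of infinite mass. If $s>1$ then $E$ may be infinite as well.

\begin{theorem}\label{Main}
Let $M$ be a non-flat simply connected symmetric space of nonpositive curvature and dimension $d\geq3$, or any other manifold satisfying (H1) and (H2) below. Assume that
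\begin{equation}\label{range}
s=1,\qquad\text{or}\qquad 1<s<3/2\ \text{ and }\ d\leq6.
\end{equation}
Fix $z\geq10$ with $z>2+6/(3-2s)$, and define $\zeta$ by $2/z+d/\zeta=d/2-1$.

(a) (Global well-posedness) For every $\phi\in\HH^s$, \eqref{NLS} has a unique solution $u\in C(\R:\HH^s)$. The map $\phi\mapsto u$ is continuous from $\HH^s$ to $L^\infty(\R:\HH^s)$. If $s=1$ then $E(u)$ is conserved.

(b) (Scattering) One has
\begin{equation}\label{bound}
\|u\|_{L^z_tL^\zeta_x(\R\times M)}+\sup_t\|u(t)\|_{\HH^s}\leq C(\|\phi\|_{\HH^s}),
\end{equation}
and there are $u_\pm\in\HH^s$ such that $\|u(t)-e^{it\Delta}u_\pm\|_{\HH^s}\to0$ as $t\to\pm\infty$.

(c) (Finite mass) If $\phi\in H^1$ then the mass is conserved, the continuity and scattering statements hold in $H^1$, and
$\|u\|_{L^{2(d+2)/(d-2)}_{t,x}}\leq C(\|\phi\|_{\HH^s})\|\phi\|_{H^1}$.
\end{theorem}

Part (c) contains the theorems of \cite{IPS,ZZZ}. It also covers, for instance, the complex and quaternionic hyperbolic spaces, $SL(n,\R)/SO(n)$, $\H^2\times\R$, and the Damek--Ricci spaces. Parts (a) and (b) go beyond \cite{IPS} already on $\H^3$. There one may take $s=1$ and $z=\zeta=10$, so the $L^{10}_{t,x}$ norm is controlled by \eqref{energy} alone.

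To see what the range of $s$ means, consider the data $(1+r^2)^{\beta/2}/\cosh r$ on $\H^3$, where $r$ is the distance to the origin. They belong to $H^1$ only if $\beta<-1/2$. Theorem \ref{Main} applies for all $\beta<1$ (see Section \ref{sharp}), and one cannot go further.

\begin{proposition}\label{Sharp}
On $\H^3$, equation \eqref{NLS} has a solution $e^{-it}Q$ with $Q$ radial, positive, and $Q\sim cre^{-r}$ as $r\to\infty$. For $s=3/2$ there is no $z\geq10$ for which the $L^z_tL^\zeta_x$ bound in \eqref{bound} holds for all $\phi\in H^1(\H^3)$.
\end{proposition}

We do not claim that $3/2$ is optimal in higher rank or in the presence of a Euclidean factor. The case $d\geq7$, $s>1$ is left open, because our argument there needs the derivative of the nonlinearity to be locally Lipschitz.

The proof has three components.
\begin{enumerate}
\item A perturbative theory in norms that are summed over unit time intervals. Scattering in $\HH^s$ is obtained from the differences $u(t+\tau)-u(t)$, which have finite mass.
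\item Morawetz estimates that do not involve the mass of $u$. The weight is a Busemann function; a radial weight with constant Laplacian was used on $\H^d$ in \cite{IS}. For $s>1$ we subtract from $u$ a small exact solution that carries the lowest frequencies. Coupled energy and Morawetz estimates for a forced equation appear in a different setting in \cite{KMV}.
\item A bound on the number of concentration bubbles. We subdivide time as in \cite{B}. As in \cite{IPS}, the Euclidean theorem is used as a black box. The use of weak limits and their weak scattering behaviour, in place of a stability theory, is inspired by Kwak's work on tori \cite{Kw}. Here each bubble emits a linear wave, and Bessel's inequality bounds the number of these waves.
\end{enumerate}
The space $\HH^1(\H^d)$ itself is familiar from elliptic problems \cite{MS} and from the shifted wave equation \cite{SS}.

Section \ref{prelim} contains the linear estimates. In Section \ref{mainproof} we reduce Theorem \ref{Main} to Propositions \ref{Mor} and \ref{Key}. The first is proved in Section \ref{morsec}, and the second in Sections \ref{Eucl} and \ref{keysec}. Proposition \ref{Sharp} is proved in Section \ref{sharp}.

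\section{Preliminaries}\label{prelim}

We write $\|\cdot\|_r$ for the norm of $L^r$, $\langle\cdot,\cdot\rangle$ for the $L^2$ inner product, and $F(u)=|u|^au$. Note that $q=2+a$.

\subsection{The class of manifolds}
Let $M$ be complete, with positive injectivity radius, and with all covariant derivatives of the curvature bounded. Then the Sobolev and Gagliardo--Nirenberg inequalities hold. Moreover $\|Df\|_r\approx\|f\|_{W^{1,r}}$ for $1<r<\infty$, where $D=(1-\Delta)^{1/2}$; see \cite[Chapter 7]{Tr}. We assume the following for some $\rho>0$, with $L=-\Delta-\rho^2$ and $U(t)=e^{-itL}$.

\medskip
\noindent(H1) There is a smooth convex function $b$ with $|\nabla b|=1$ and $\Delta b=2\rho$.

\smallskip
\noindent(H2) $\|U(t)\|_{L^1\to L^\infty}\lesssim|t|^{-d/2}$ for $0<|t|\leq1$, and $\|U(t)\|_{L^{r'}\to L^r}\lesssim_r|t|^{-3/2}$ for $|t|\geq1$ and $2<r\leq\infty$.
\medskip

Let $G/K$ be an irreducible symmetric space of noncompact type, and let $\rho_0$ be the half sum of the positive roots. In Iwasawa coordinates $x=n\exp(Y)K$, the function $b=-\langle\rho_0,Y\rangle/|\rho_0|$ is a Busemann function, hence convex. It satisfies (H1) with $\rho=|\rho_0|$, because $\Delta$ acts on functions of $Y$ as $\Delta_Y-2\partial_{\rho_0}$. Property (H2) is contained in the kernel and dispersive estimates of \cite{AMPVZ}. On Damek--Ricci spaces the Busemann functions satisfy (H1), and (H2) is proved in \cite{APV}.

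Both properties survive rescaling of the metric. They also pass to products of such spaces with each other and with $\R^k$: take $\rho^2=\sum\rho_i^2$ and $b=\rho^{-1}\sum\rho_ib_i$, and use Minkowski's inequality for (H2). By the de Rham decomposition, this covers all the symmetric spaces in Theorem \ref{Main}.

An integration by parts shows that
\begin{equation}\label{form}
\|f\|_{\HH^1}^2=\langle Lf,f\rangle=\|\nabla f+\rho f\nabla b\|_2^2,
\end{equation}
so $L\geq0$. By interpolation,
\begin{equation}\label{disp}
\|U(t)\|_{L^{q'}\to L^q}\lesssim\min(|t|^{-1},|t|^{-3/2}).
\end{equation}
From now on we multiply $u$ by $e^{i\rho^2t}$ and study the equivalent equation
\begin{equation}\label{eq}
i\partial_tu=Lu+F(u).
\end{equation}
Unless stated otherwise, $s\in[1,3/2)$ and $d\geq3$ are arbitrary, and $z,\zeta$ are as in Theorem \ref{Main}.

\subsection{The spaces $\HH^s$}
Let $\Pi_\kappa=\mathbf 1_{[0,\kappa^2]}(L)$. We write $f^\lo=\Pi_1f$, $f^\hi=f-f^\lo$, and $f_j=(\Pi_{2^{-j}}-\Pi_{2^{-j-1}})f$ for $j\geq0$.

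\begin{lemma}\label{low}
If $2<r\leq q$ and $0<\kappa\leq1$ then $\|\Pi_\kappa f\|_{W^{1,r}}\lesssim\kappa^{3/2}\|f\|_2$. Consequently
\begin{equation}\label{hilo}
\|f^\hi\|_{H^1}+\|f^\lo\|_{W^{1,r}}\lesssim\|f\|_{\HH^s},
\end{equation}
and $\HH^s$ embeds in $L^q$.
\end{lemma}

\begin{proof}
Choose a real $\chi\in C_0^\infty(\R)$ with $\chi\geq\mathbf 1_{[0,1]}$ on $[0,\infty)$ and $\int_\R\chi=0$. Then $|\widehat\chi(t)|\lesssim\min(|t|,1)$. Since $\|U(t)\|_{L^{r'}\to L^r}\lesssim|t|^{-3/2}$ for all $t\neq0$,
\[
\|\Pi_\kappa f\|_2^2\leq\langle\chi(L/\kappa^2)f,f\rangle\lesssim\|f\|_{r'}^2\int\kappa^2\min(\kappa^2|t|,1)|t|^{-3/2}dt\lesssim\kappa^3\|f\|_{r'}^2.
\]
The first claim follows by duality, as $D\Pi_1$ is bounded on $L^2$. In particular $L$ has trivial kernel. Summing $\|f_j\|_{W^{1,r}}\lesssim2^{-j(3/2-s)}\|f\|_{\HH^s}$ gives \eqref{hilo}. Finally, $L:\HH^s\to H^{-1}$ is bounded and injective by the spectral theorem, so the map $\HH^s\to L^q$ is injective.
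\end{proof}

The spectral theorem also gives, with $d\nu=\min(\tau^{-2},\tau^{-1-s})\,d\tau$,
\begin{equation}\label{diff}
\|f\|_{\HH^s}^2\approx\int_0^\infty\|(U(\tau)-1)f\|_2^2\,d\nu(\tau).
\end{equation}

\subsection{Dispersive estimates}
Define $r(p)$ and $\zeta(p)$ by
\[
2/p+d/r(p)=d/2,\qquad 2/p+d/\zeta(p)=d/2-1,
\]
so that $r(2)=q$ and $\zeta(z)=\zeta$. Let $P=z-2$; then $P\geq8$ and $P>6/(3-2s)$. Our scattering norm is
\[
\|u\|_{Z(I)}^z=\int_I\big(\|u(t)\|_\zeta^z+\|u(t)\|_q^z\big)\,dt.
\]
On intervals $I$ of length at most $1$ we use the spaces
\[
S(I)=L^2_tL^q_x\cap L^z_tL^{r(z)}_x,\qquad\Sigma(I)=S(I)+L^\infty_tL^q_x,\qquad N(I)=L^2_tL^{q'}_x.
\]
A superscript $1$ means that the norm is applied to $Du$. For a general interval $I$ we set $I_m=I\cap[m,m+1]$, and $\|u\|_{\ell^pX(I)}$ denotes the $\ell^p$ norm of the sequence $(\|u\|_{X(I_m)})_{m\in\mathbb Z}$.

For $|I|\leq1$, Sobolev embedding and H\"older's inequality give
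\begin{gather}
\|u\|_{Z(I)}+\|u\|_{L^P_tL^{\zeta(P)}_x(I)}\lesssim\|u\|_{\Sigma^1(I)},\label{emb}\\
\||u|^aw\|_{N(I)}\lesssim\|u\|_{Z(I)}^a\|w\|_{\Sigma(I)},\qquad\|F(u)\|_{N^1(I)}\lesssim\|u\|_{Z(I)}^a\|u\|_{\Sigma^1(I)}.\label{prod}
\end{gather}
In \eqref{prod}, the $S$ part of $w$ is placed in $L^p_tL^{r(p)}_x$ with $1/p=1/2-a/z$, so $2<p\leq z$. For the $L^\infty_tL^q_x$ part we place $u$ in $L^z_tL^q_x$ and use $2a\leq z$.

\begin{lemma}\label{Str}
Let $t_0$ be the left endpoint of $I$ and $\I h(t)=\int_{t_0}^tU(t-t')h(t')\,dt'$. Then, uniformly in $I$,
\begin{gather}
\|U(t)f\|_{\ell^2S}\lesssim\|f\|_2,\qquad\|\I h\|_{L^\infty_tL^2_x\cap L^2_tL^q_x}\lesssim\|h\|_{L^2_tL^{q'}_x+L^1_tL^2_x},\label{S1}\\
\|\I h\|_{\ell^p\Sigma}\lesssim\|h\|_{\ell^pN},\qquad1\leq p\leq\infty,\label{S2}\\
\|\I h\|_{L^{q'}_tL^q_x}\lesssim\|h\|_{L^{q'}_tL^{q'}_x},\label{S3}\\
\|U(t)f\|_{\ell^P\Sigma^1}+\|U(t)f\|_{S^1([0,1])}\lesssim\|f\|_{\HH^s}.\label{S4}
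\end{gather}
\end{lemma}

\begin{proof}
On intervals of length at most $2$ we have $\|U(t)\|_{L^1\to L^\infty}\lesssim|t|^{-d/2}$. This implies all the Strichartz estimates for the pairs $(p,r(p))$, $2\leq p\leq\infty$, by Keel--Tao \cite{KT}. It also implies that $\I:L^p_tL^{q'}_x\to L^p_tL^q_x$ is bounded for $q'\leq p\leq q$, by the sharp case of Foschi's theorem \cite[Theorem 1.4]{Fo}. These facts control the contribution of $I_{m'}$ to $I_m$ when $|m-m'|\leq1$.

When $|m-m'|\geq2$, (H2) bounds this contribution from $L^1_tL^{r'}_x$ to $L^\infty_tL^r_x$ by $C|m-m'|^{-3/2}$. Young's inequality now gives \eqref{S2} and \eqref{S3}. The same splitting applied to $TT^*$, for $r=q$ and $r=r(z)$, gives the first bound in \eqref{S1}. The second follows from the first, duality, and \eqref{S2} with $p=2$.

For $f^\hi$, \eqref{S4} follows from \eqref{S1}. The $S^1([0,1])$ bound for $f^\lo$ follows from \eqref{hilo}. Applying \eqref{S1} to $Df_j$ and $DLf_j$, and using Sobolev embedding in time, we bound $DU(t)f_j$ in $\ell^2L^\infty_tL^q_x$ by $C\|f_j\|_2$. By Lemma \ref{low}, its norm in $\ell^\infty L^\infty_tL^q_x$ is at most $C2^{-3j/2}\|f_j\|_2$. Its norm in $\ell^PL^\infty_tL^q_x$ is therefore at most $C2^{-j(3/2-s-3/P)}\|f\|_{\HH^s}$, which is summable in $j$.
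\end{proof}

By Duhamel's formula and \eqref{S1}, a solution of \eqref{eq} with $\sup_t\|u(t)\|_{\HH^s}\leq A$ satisfies
\begin{equation}\label{holder}
\|u(t)-u(t')\|_2\leq C(A)|t-t'|^{1/2}
\end{equation}
for $|t-t'|\leq1$. If $s=1$, this holds for all $t,t'$.

\subsection{Two lemmas}

\begin{lemma}\label{Gron}
Assume that $w=w^0-i\I h$ on $I$, that $w$ is locally in $\Sigma$, and that
\[
\|h\|_{N(I')}\lesssim\big(\|u_1\|_{Z(I')}+\|u_2\|_{Z(I')}\big)^a\|w\|_{\Sigma(I')}\quad\text{for }I'\subseteq I,\ |I'|\leq1,
\]
where $\|u_1\|_{Z(I)},\|u_2\|_{Z(I)}\leq\Lambda$. Then, for $1\leq p\leq\infty$ and with $C(\Lambda)$ nondecreasing,
\[
\|w\|_{\ell^p\Sigma(I)}\leq C(\Lambda)\|w^0\|_{\ell^p\Sigma(I)},\qquad\|h\|_{\ell^pN(I)}\leq C(\Lambda)\Lambda^a\|w^0\|_{\ell^p\Sigma(I)}.
\]
\end{lemma}

\begin{proof}
We may assume that $I$ is compact. Divide it into $O(1+(\Lambda/\eta)^z)$ consecutive intervals $I^j$ on which both $Z$ norms are at most $\eta$. By \eqref{S2},
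\[
\|w\|_{\ell^p\Sigma(I^j)}\leq\|w^0\|_{\ell^p\Sigma(I)}+C\eta^a\sum_{i\leq j}\|w\|_{\ell^p\Sigma(I^i)}.
\]
Take $\eta$ small and use induction on $j$.
\end{proof}

By \eqref{prod}, the lemma applies to $w=u$, to $w=Du$, and to differences of solutions. In particular, by \eqref{S4},
\begin{equation}\label{persist}
\|u\|_{Z(I)}\leq\Lambda\ \Longrightarrow\ \|u\|_{\ell^P\Sigma^1(I)}+\Lambda^{-a}\|F(u)\|_{\ell^PN^1(I)}\leq C(\Lambda)\|u(t_0)\|_{\HH^s}.
\end{equation}

We also need a known refinement of the Sobolev inequality.

\begin{lemma}\label{refined}
If $\beta=\sup_{x\in M,\,R\leq1}R^{-1}\|f\|_{L^2(B(x,R))}$, then $\|f\|_q\lesssim\beta^{2/d}\|f\|_{H^1}^{1-2/d}$.
\end{lemma}

\begin{proof}
Let $g$ be the maximal function of $|f|+|\nabla f|$ over balls of radius at most $1$. By the Poincar\'e inequality, $|f|\lesssim Rg+\beta R^{1-d/2}$ almost everywhere, for all $R\leq1$.  Where $g\geq\beta$ take $R=(\beta/g)^{2/d}$, and elsewhere use $|f|\leq g$. In both cases $|f|\lesssim\beta^{2/d}g^{1-2/d}$. It remains to note that $(1-2/d)q=2$ and $\|g\|_2\lesssim\|f\|_{H^1}$.
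\end{proof}

\section{Proof of the main theorem}\label{mainproof}

A solution on $I$ is a function $u\in C(I:\HH^s)$ that satisfies Duhamel's formula for \eqref{eq}. By time reversal it suffices to consider $t\geq0$.

\begin{proposition}\label{LWP}
(Local well-posedness) Every $\phi\in\HH^s$ generates a unique maximal solution on some interval $[0,T^*)$. Locally in time, $u\in S^1$ and $F(u)\in N^1$. If $T^*<\infty$ then $\|u\|_{Z([0,T^*))}=\infty$. For $T<T^*$, the map $\phi\mapsto u-U(t)\phi\in C([0,T]:H^1)$ is defined and continuous near $\phi$. If $\phi\in H^1$ then the mass and $E$ are conserved.
\end{proposition}

\begin{proof}
We follow the standard argument; see \cite{Ca}. By \eqref{S4}, $\|U(t)\phi\|_{S^1(I)}\leq\delta$ on a short interval $I$. If $\delta$ is small, \eqref{emb}, \eqref{prod} and the Strichartz estimates show that the Duhamel map is a contraction of $\{\|u\|_{S^1(I)}\leq2\delta\}$ for the metric of $S(I)$.

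The difference $w$ of two solutions with the same data lies in $L^\infty_t(L^2_x\cap L^q_x)$. By continuity in $L^q$, each solution is the sum of a bounded function and a function that is small in $L^\infty_tL^q_x$. Hence \eqref{S1} forces $w=0$ on short intervals, which proves uniqueness. If $T^*$ and $\|u\|_{Z([0,T^*))}$ are finite, then \eqref{persist} shows that $u(t)$ converges in $\HH^s$ as $t\to T^*$, so $u$ can be continued.

Let $\phi_k\to\phi$. On $I$ the solutions $u_k$ converge to $u$ in $S$, and they are bounded in $L^\infty_tL^q_x$. So $F'(u_k)-F'(u)$ tends to zero in $L^2_tL^{d/2}_x$ and is bounded in $L^{z/a}_tL^{\zeta/a}_x$. Approximating $\nabla u$ in $S$ by bounded functions of compact support, we get $(F'(u_k)-F'(u))\nabla u\to0$ in $N$. The term $F'(u_k)\nabla(u_k-u)$ is absorbed because $\delta$ is small. Thus $u_k\to u$ in $S^1$ and $F(u_k)\to F(u)$ in $N^1$. Iteration gives continuity on $[0,T]$.

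For $H^1$ data we have $u\in L^2_tW^{1,q}_x$ and $F(u)\in L^2_tW^{1,q'}_x\subset L^2_{t,x}$ locally. This regularity justifies the usual derivation of the conservation laws, as in \cite{Oz}.
\end{proof}

By \eqref{emb}, \eqref{persist} and a continuity argument, small data in $\HH^s$ generate global solutions with $\|u\|_Z\lesssim\|\phi\|_{\HH^s}$.

\begin{proposition}\label{Scat}
(Scattering criterion) If $\|u\|_{Z([0,\infty))}\leq\Lambda$ then
\begin{equation}\label{scat}
\sup_{t\geq0}\|U(-t)u(t)-\phi\|_{\HH^s}\leq C(\Lambda)\Lambda^a\|\phi\|_{\HH^s},
\end{equation}
and $U(-t)u(t)$ converges in $\HH^s$ as $t\to\infty$. If $\phi\in H^1$, the same holds with $H^1$ in place of $\HH^s$, and $\|Du\|_{L^\infty_tL^2_x\cap L^2_tL^q_x}\leq C(\Lambda)\|\phi\|_{H^1}$.
\end{proposition}

\begin{proof}
Let $e(t,\tau)=u(t+\tau)-U(\tau)u(t)$. For $\tau\leq1$ we have $\|e(t,\tau)\|_2\leq\int_t^{t+\tau}\|F(u)\|_2$, and we use Hardy's inequality together with $W^{1,q'}\subset L^2$. For $\tau\geq1$, \eqref{S1} and H\"older's inequality give $\|e(t,\tau)\|_2^2\lesssim\tau^{1-2/P}\|F(u)\|^2_{\ell^PN}$. Since $s\geq1$, \eqref{persist} yields
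\begin{equation}\label{err}
\Big(\int_0^\infty\|e(t,\tau)\|_2^2\,d\nu\Big)^{1/2}\lesssim\|F(u)\|_{\ell^PN^1}\leq C(\Lambda)\Lambda^a\|\phi\|_{\HH^s}.
\end{equation}

Now let $w_\tau(t)=u(t+\tau)-u(t)=(U(\tau)-1)u(t)+e(t,\tau)$. This is a difference of two solutions. Lemma \ref{Gron} with $p=2$ and \eqref{S1} give
\[
\|U(-t)w_\tau(t)-w_\tau(0)\|_2\leq C(\Lambda)\Lambda^a\|w_\tau(0)\|_2.
\]
By \eqref{diff} and \eqref{err}, $\int\|w_\tau(0)\|_2^2\,d\nu\leq C(\Lambda)\|\phi\|_{\HH^s}^2$. Moreover
\[
(U(\tau)-1)\big(U(-t)u(t)-\phi\big)=U(-t)w_\tau(t)-w_\tau(0)-U(-t)e(t,\tau)+e(0,\tau).
\]
Integrating in $d\nu$ and using \eqref{diff} we obtain \eqref{scat}. For $H^1$ data, the corresponding bounds follow directly from \eqref{S1} and Lemma \ref{Gron} with $w=Du$ and $p=2$.

Convergence follows by applying \eqref{scat} from a large initial time $T$, since $\|u\|_{Z([T,\infty))}\to0$.
\end{proof}

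The next two propositions contain the large-data analysis. They are stated for solutions with values in $H^1$, but the constants do not depend on the $H^1$ norm.

\begin{proposition}\label{Mor}
(Morawetz estimate) Assume \eqref{range}. There is $\gamma<1$, and for every $A_0$ there is $A$, such that every $H^1$ solution on $[0,T^*)$ with $\|\phi\|_{\HH^s}\leq A_0$ satisfies
\[
\sup_t\|u(t)\|_{\HH^s}\leq A,\qquad\int_I\|u(t)\|_q^q\,dt\leq A|I|^\gamma\quad\text{for }I\subseteq[0,T^*),\ |I|\geq1.
\]
\end{proposition}

\begin{proposition}\label{Key}
For every $A$ there are $\eps_0>0$ and $\Lambda$ with the following property. If $u$ is an $H^1$ solution on a compact interval $I$, and
\[
\sup_{t\in I}\|u(t)\|_{\HH^s}\leq A,\qquad\sup_m\|u\|_{L^2_tL^q_x(I_m)}\leq\eps_0,
\]
then $\|u\|_{Z(I)}\leq\Lambda$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Main}]
Assume first that $\phi\in H^1$ and $\|\phi\|_{\HH^s}\leq A_0$. Constants may depend on $A_0$. By Proposition \ref{Mor}, $u$ is bounded in $\HH^s$, hence in $L^q$. So Proposition \ref{Key} applies on all intervals of length at most $c\eps_0^2$. Therefore $u$ is global and
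\begin{equation}\label{unit}
\sup_{t\geq0}\|u\|_{Z([t,t+1])}\leq C.
\end{equation}

To obtain a global bound we look for long intervals on which $u$ is small, as in the classical scheme of \cite{GV}. Let $\delta>0$ be small. By \eqref{S4}, there are at most $C\delta^{-P}$ integers $m$ with $\|U(t)\phi\|_{\Sigma([m,m+1])}>\delta$. Removing these unit intervals from $[0,\infty)$ leaves at most $C\delta^{-P}+1$ intervals. In view of \eqref{unit}, it suffices to bound $\|u\|_{Z(I)}$ by $C(\delta)$ for each of these remaining intervals $I$.

Choose $n$ with $A(n\delta^{-2})^\gamma\leq n\delta^2$. If $|I|\leq n\delta^{-2}$ we use \eqref{unit}. Otherwise, among the first $n$ consecutive subintervals of $I$ of length $\delta^{-2}$ there is one, $[t_0-\delta^{-2},t_0]$, on which $\int\|u\|_q^q\,dt\leq\delta^2$. For $t\geq t_0$ write
\[
U(t-t_0)u(t_0)=U(t)\phi-i\Big(\int_0^{t_0-\delta^{-2}}+\int_{t_0-\delta^{-2}}^{t_0}\Big)U(t-t')F(u(t'))\,dt'.
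\]
By \eqref{disp}, the first integral is $O(\delta)$ in $L^\infty_tL^q_x$. Since $\|F(u)\|_{q'}^2\leq C\|u\|_q^q$, the second is $O(\delta)$ in $\ell^\infty\Sigma$, by \eqref{S2}. Hence
\[
\|U(t-t_0)u(t_0)\|_{\ell^\infty\Sigma(I\cap[t_0,\infty))}\leq C\delta.
\]

Suppose that $I'=[t_0,t_1]\subseteq I$ and $\sup_m\|u\|_{L^2_tL^q_x(I'_m)}\leq\eps_0$. Then $\|u\|_{Z(I')}\leq\Lambda$ by Proposition \ref{Key}. Lemma \ref{Gron} with $w=u$ and $p=\infty$ improves the assumption to $\sup_m\|u\|_{L^2_tL^q_x(I'_m)}\leq C(\Lambda)\delta$. We fix $\delta$ so that $C(\Lambda)\delta\leq\eps_0/2$. By continuity in $t_1$, we conclude that $\|u\|_{Z(I\cap[t_0,\infty))}\leq\Lambda$. The part of $I$ before $t_0$ is covered by \eqref{unit}. We have proved
\begin{equation}\label{glob}
\|u\|_{Z([0,\infty))}\leq C(A_0).
\end{equation}

For general $\phi\in\HH^s$, approximate by $H^1$ data. Proposition \ref{LWP} and Fatou's lemma give the bound \eqref{glob} on every compact subinterval of $[0,T^*)$, so $T^*=\infty$. Conservation of $E$ for $s=1$ follows by the same approximation. Proposition \ref{Scat} and Sobolev embedding now give all the bounds and the scattering statements.

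It remains to show that the continuous dependence is uniform in time. Let $\phi_k\to\phi$ and $\delta>0$. By \eqref{persist} and \eqref{S2}, $\|U(t-T)u(T)\|_{\ell^P\Sigma^1([T,\infty))}\leq\delta$ for large $T$. By Proposition \ref{LWP} and \eqref{S4}, the same holds for $u_k$, with $2\delta$, when $k$ is large. Lemma \ref{Gron} and \eqref{glob} then show that $u$ and $u_k$ are $O(\delta)$ in $Z([T,\infty))$. By \eqref{scat}, after time $T$ they stay within $O(\delta^a)$ of their free evolutions. This proves the claim in $\HH^s$, and the same argument works in $H^1$.
\end{proof}

\section{Proof of Proposition \ref{Mor}}\label{morsec}

Let $\partial_b=\nabla b\cdot\nabla$ and $\A=\partial_b+\rho$. By (H1), $\A$ is skew-symmetric, and $\|\A f\|_2\leq\|f\|_{\HH^1}$ by \eqref{form}. Define the Morawetz action $\mathcal M(f)=\Im\langle\A f,f\rangle$.

\begin{lemma}\label{ident}
If $w\in C([t_1,t_2]:H^1)$ solves $i\partial_tw=Lw+G$ with $G\in L^2_{t,x}$, then
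\[
\mathcal M(w(t_2))-\mathcal M(w(t_1))\geq2\int_{t_1}^{t_2}\Re\langle G,\A w\rangle\,dt.
\]
\end{lemma}

\begin{proof}
If $w\in C([t_1,t_2]:H^2)$ then $\frac d{dt}\mathcal M(w)=2\Re\langle Lw+G,\A w\rangle$. Since $\Delta b=2\rho$,
\[
\Re\langle Lw,\A w\rangle=\int_M\nabla^2b(\nabla w,\nabla\overline w)\geq0.
\]
The integration by parts is justified because $0\leq\nabla^2b\leq2\rho$. In general, apply this to $(1-\delta\Delta)^{-1}w$ and let $\delta\to0$.
\end{proof}

\subsection{The case $s=1$}
Conservation of $E$ bounds $u$ in $\HH^1$. We have $\Re\langle F(u),\A u\rangle=(2\rho/d)\|u\|_q^q$, and by skew-symmetry
\[
\mathcal M(u(t_2))-\mathcal M(u(t_1))=\Im\big\langle\A(u(t_2)+u(t_1)),\,u(t_2)-u(t_1)\big\rangle.
\]
By \eqref{holder}, this is at most $C(A_0)|t_2-t_1|^{1/2}$. Lemma \ref{ident} gives the proposition with $\gamma=1/2$.

\subsection{The case $1<s<3/2$, $d\leq6$}
Now $a\geq1$. In this subsection implicit constants do not depend on $A_0$.

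\medskip
{\bf Step 1: the background solution.} Choose $s'\in(s,3/2)$ with $z>2+6/(3-2s')$. Let $\eps$ be a small constant, independent of $A_0$, and choose $\kappa\leq1$ with $\kappa^{s'-s}A_0\leq\eps$. Then $v_0=\Pi_\kappa\phi$ satisfies $\|v_0\|_{\HH^{s'}}\leq\eps$. Let $v$ be the $H^1$ solution with data $v_0$. By the small-data theory, and Proposition \ref{Scat} for both $s'$ and $s$, $v$ is global and
\begin{equation}\label{v1}
\|v\|_{Z([0,\infty))}+\|v\|_{L^\infty_tL^q_x}\lesssim\eps,\qquad\sup_t\|v(t)\|_{\HH^s}\lesssim A_0.
\end{equation}
We claim that also
\begin{equation}\label{v2}
\|\partial_tv\|_{L^\infty_tL^2_x}+\|v\|_{L^\infty_tW^{1,q}_x}\lesssim\eps.
\end{equation}

The Gagliardo--Nirenberg inequality gives
\begin{equation}\label{GN}
\|F(f)\|_2\lesssim\|f\|_q^a\|f\|_{W^{1,q}}.
\end{equation}
Together with \eqref{hilo} this shows that $\|Lv_0+F(v_0)\|_2\lesssim\eps$. We apply \eqref{S1} to $v-v_0$ on $[0,\tau]$, and then to $v(\cdot+\tau)-v$. In both cases the difference of the nonlinearities is absorbed, because the $L^\infty_tL^q_x$ norms are small. We obtain
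\[
\|v(t+\tau)-v(t)\|_2\lesssim\|v(\tau)-v_0\|_2\lesssim\eps\tau,
\]
which is the first bound in \eqref{v2}. Next, $(1-\Delta)v=(1+\rho^2)v+i\partial_tv-F(v)$, and $(1-\Delta)^{-1}$ maps both $L^q$ and $L^2$ to $W^{1,q}$. So \eqref{GN} gives $\|v(t)\|_{W^{1,q}}\lesssim\eps+\eps^a\|v(t)\|_{W^{1,q}}$. The left side is finite for almost every $t$, and \eqref{v2} follows.

\medskip
{\bf Step 2: relative energy, mass and Morawetz action.} Let $w=u-v$ and $h(t)=\|w(t)\|_q$. Fix $T<T^*$ and define
\[
m=\sup_{[0,T]}\|w(t)\|_2,\qquad X=\int_0^Th^2\,dt,\qquad B=\int_0^Th^q\,dt.
\]
We write $C_0$ for constants that depend on $A_0$ but not on $T$. Note that $\|w(0)\|_{H^1}\lesssim\kappa^{-s}A_0\leq C_0$. We have $i\partial_tw=Lw+G$, where $G=F(v+w)-F(v)$. Let
\[
V=\frac{|v+w|^q-|v|^q}q-\Re(F(v)\overline w),\qquad G_2=G-F'(v)w,
\]
where $F'$ is the real differential. By convexity, $V\geq0$. Considering separately $|w|\leq|v|$ and $|w|\geq|v|$, and using $a\geq1$, we find
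\begin{align*}
|G-F(w)||w|+\big|V-|w|^q/q\big|&\lesssim|v|^a|w|^2+|v||w|^{a+1},\\
|G_2|&\lesssim|v|^{a-1}|w|^2+|w|^{a+1}.
\end{align*}
Since $2\leq a+1\leq q$, \eqref{v2} and H\"older's inequality give
\begin{equation}\label{errors}
\int_M\Big(|G-F(w)||w|+\big|V-|w|^q/q\big|+|G_2||\nabla v|\Big)\lesssim\eps(h^2+h^q).
\end{equation}

Expanding $E(v+w)$ and using the equation for $v$, we get the identity
\[
\frac12\|w\|_{\HH^1}^2+\int_MV=E(u)-E(v)-\Re\langle i\partial_tv,w\rangle.
\]
The difference $E(u)-E(v)$ is constant. Evaluating the identity at $t=0$ shows that it is at most $C_0$. Therefore
\begin{equation}\label{En}
\sup_{[0,T]}\|w\|_{\HH^1}^2\lesssim C_0+m.
\end{equation}

Since $\frac d{dt}\|w\|_2^2=2\Im\langle G-F(w),w\rangle$, \eqref{errors} gives
\begin{equation}\label{Ma}
m^2\lesssim C_0+\eps(X+B).
\end{equation}

Finally, $\partial_bV=\Re(G\,\partial_b\overline w)+\Re(G_2\,\partial_b\overline v)$, because $F'(v)$ is symmetric. Integrating by parts, for almost every $t$,
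\[
\Re\langle G,\A w\rangle=\rho\Re\langle G,w\rangle-2\rho\int_MV-\Re\langle G_2,\partial_bv\rangle=\frac{2\rho}dh^q+O\big(\eps(h^2+h^q)\big).
\]
Lemma \ref{ident} and \eqref{En} now give
\begin{equation}\label{Mo}
B\lesssim C_0+m^{3/2}+\eps(X+B).
\end{equation}

\medskip
{\bf Step 3: closing the estimates.} We claim that
\begin{equation}\label{XB}
X\lesssim C_0+B.
\end{equation}
The coefficient of $B$ must be independent of the size of $w$. This is the reason for using \eqref{S3}.

Let $\eta\leq1$ be a small constant, assume $\eps\leq\eta$, and set $\Omega=\{t\in[0,T]:h(t)\leq\eta\}$. Then $\|G\|_{q'}\lesssim\eta^ah$ on $\Omega$, and $\|G\|_{q'}\lesssim h^{q-1}$ off $\Omega$. Write $w=w_1+w_2$ with $w_2=-i\I(\mathbf 1_{\Omega^c}G)$. By \eqref{S1} and \eqref{S3},
\[
\int_0^T\|w_1\|_q^2\,dt\lesssim C_0+\eta^{2a}\int_\Omega h^2\,dt,\qquad\int_0^T\|w_2\|_q^{q'}dt\lesssim B.
\]
On $\Omega$ we have $h\leq\|w_1\|_q+\min(1,\|w_2\|_q)$, so $h^2\leq2\|w_1\|_q^2+2\|w_2\|_q^{q'}$. Fixing $\eta$ small, we obtain $\int_\Omega h^2\lesssim C_0+B$. Also $\int_{\Omega^c}h^2\leq\eta^{-a}B$. This proves \eqref{XB}.

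We now fix $\eps$ small. Then \eqref{Mo} and \eqref{XB} give $X+B\lesssim C_0+m^{3/2}$, and \eqref{Ma} gives $m^2\lesssim C_0+m^{3/2}$. Hence $m+B\leq C_0$, and $\sup_t\|w(t)\|_{H^1}\leq C_0$ by \eqref{En}. Combining this with \eqref{v1}, we get
\[
\sup_t\|u(t)\|_{\HH^s}\leq C_0,\qquad\int_I\|u\|_q^q\,dt\lesssim C_0+|I|^{1-q/z}.
\]
This completes the proof of Proposition \ref{Mor}.\qed

\section{Euclidean limits}\label{Eucl}

We use the results of \cite{CKSTT,RV,V} in the following form, which includes their standard consequences for Strichartz norms.

\begin{theorem}\label{EuclThm}
For every $v_0\in\dot H^1(\R^d)$, the equation $(i\partial_\tau+\Delta)v=F(v)$ has a global solution $v\in C(\R:\dot H^1)$ with $v(0)=v_0$. It conserves the energy and satisfies $\|v\|_{L^z_\tau L^\zeta_y}\leq C(\|\nabla v_0\|_2)$. Moreover $e^{-i\tau\Delta}v(\tau)$ converges in $\dot H^1$ as $\tau\to\infty$.
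\end{theorem}

Adapting the terminology of \cite{IPS}, a \emph{frame} is a sequence $(R_k,t_k,x_k)\in(0,1]\times\R\times M$ with $R_k\to0$. Two frames are \emph{equivalent} if
\[
\frac{R_k}{R_k'}+\frac{R_k'}{R_k}+\frac{|t_k-t_k'|+\operatorname{dist}(x_k,x_k')^2}{R_kR_k'}
\]
is bounded, and \emph{orthogonal} if this quantity tends to infinity. Given a frame, we identify $T_{x_k}M$ isometrically with $\R^d$ and rescale by
\[
\widetilde u_k(\tau,y)=R_k^{(d-2)/2}u_k\big(t_k+R_k^2\tau,\exp_{x_k}(R_ky)\big).
\]
The rescaled metrics converge to the Euclidean metric in $C^\infty_{\rm loc}$.

For $\psi\in C_0^\infty(\R^d)$, let $\psi_k$ be the function supported near $x_k$ whose rescaling is $\psi$. We call $\Psi_k(t)=U(t-t_k)\psi_k$ the associated \emph{test wave}. We have $\|\Psi_k(t)\|_{\HH^1}\to\|\nabla\psi\|_2$ and
\begin{equation}\label{test}
\begin{gathered}
\|\psi_k\|_2+\|\psi_k\|_{W^{1,q'}}\lesssim_\psi R_k,\qquad\|\psi_k\|_{q'}\lesssim_\psi R_k^2,\\
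R_k\|L\psi_k\|_2+\|L\psi_k\|_{q'}\lesssim_\psi1.
\end{gathered}
\end{equation}

\begin{lemma}\label{limit}
Let $u_k$ be $H^1$ solutions on compact intervals $I^k\ni t_k$ with right endpoints $T_k$. Assume that $\sup_t\|u_k(t)\|_{\HH^s}\leq A$ and $\sup_k\|u_k\|_{Z(I^k)}<\infty$. Assume also that the intervals $R_k^{-2}(I^k-t_k)$ converge to a nondegenerate interval with right endpoint $\tau_*\in[0,\infty]$. Then the following hold along a subsequence.

(i) There is a solution $v$ as in Theorem \ref{EuclThm}, with $\|\nabla v(0)\|_2\lesssim A$, such that $\widetilde u_k(\tau_k)\to v(\tau)$ in $L^2_{\rm loc}$ whenever $\tau_k\to\tau\in\R$ and $t_k+R_k^2\tau_k\in I^k$.

(ii) Let $v_*=\lim_{\tau\to\tau_*}e^{-i\tau\Delta}v(\tau)$. For every test wave in this frame,
\[
\langle u_k^\hi(T_k),L\Psi_k(T_k)\rangle\to\langle\nabla v_*,\nabla\psi\rangle.
\]
\end{lemma}

\begin{proof}
(i) By \eqref{hilo}, $\widetilde u_k$ is bounded in $L^\infty_\tau H^1_{\rm loc}$, and the contribution of $u_k^\lo$ tends to zero in this space. By \eqref{holder}, $\widetilde u_k$ is equicontinuous in $\tau$ with values in $L^2_{\rm loc}$. Extend it by constants beyond the endpoints of its interval. By the Rellich and Arzel\`a--Ascoli theorems, a subsequence converges in $L^2_{\rm loc}$, locally uniformly in $\tau$. It also converges in $L^{q-1}_{\rm loc}$.

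On the limit interval, the limit $v$ therefore solves the Euclidean equation in the sense of distributions. It satisfies
\[
\|v\|_{L^\infty_\tau\dot H^1}\lesssim A,\qquad v\in L^z_\tau L^\zeta_y,\qquad\|v(\tau)-v(\tau')\|_2\leq C(A)|\tau-\tau'|^{1/2}.
\]
The difference between $v$ and the solution of Theorem \ref{EuclThm} with data $v(0)$ is locally bounded in $L^2\cap L^q$. Both functions belong to $L^z_\tau L^\zeta_y$. So the Euclidean Strichartz estimate in $L^p_\tau L^{r(p)}_y$, with $1/p=1/2-a/z$, shows on successive short intervals that the difference vanishes.

(ii) The same compactness argument shows that $\widetilde\Psi_k(\tau_k)\to e^{i\tau\Delta}\psi$ weakly in $H^1_{\rm loc}$. Let $t=t_k+R_k^2\tau_k$. Since $\|\nabla\Psi_k(t)\|_2\to\|\nabla\psi\|_2$, for any $\psi'\in C_0^\infty(\R^d)$ we have
\[
\|\nabla(\Psi_k(t)-\psi'_k)\|_2\to\|\nabla(e^{i\tau\Delta}\psi-\psi')\|_2.
\]
Also $\|\Psi_k(t)-\psi_k'\|_2\to0$, and $\langle u_k^\hi(t),L\psi_k'\rangle\to\langle\nabla v(\tau),\nabla\psi'\rangle$ by (i). Letting $\psi'\to e^{i\tau\Delta}\psi$, we obtain
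\begin{equation}\label{pair}
\langle u_k^\hi(t),L\Psi_k(t)\rangle\to\langle\nabla e^{-i\tau\Delta}v(\tau),\nabla\psi\rangle.
\end{equation}
This proves (ii) if $\tau_*<\infty$.

Assume that $\tau_*=\infty$. At all times $|\langle u_k^\lo,L\Psi_k\rangle|\leq\|Lu_k^\lo\|_2\|\psi_k\|_2\lesssim_\psi AR_k$, so we may replace $u_k^\hi$ by $u_k$. We have
\[
\Big|\frac d{dt}\langle u_k,L\Psi_k\rangle\Big|=|\langle F(u_k),L\Psi_k\rangle|\lesssim\|F(u_k)\|_{W^{1,q'}}\|\Psi_k\|_{W^{1,q}}.
\]
By \eqref{persist}, $F(u_k)$ is bounded in $\ell^\infty N^1(I^k)$. By \eqref{disp} and \eqref{test},
\[
\|\Psi_k(t)\|_{W^{1,q}}\lesssim_\psi R_k\min(|t-t_k|^{-1},|t-t_k|^{-3/2}).
\]
Applying Cauchy--Schwarz on each unit interval, we see that the pairing changes by $O(\tau^{-1/2}+R_k)$ between the times $t_k+R_k^2\tau$ and $T_k$. We conclude from \eqref{pair}, letting first $k\to\infty$ and then $\tau\to\infty$.
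\end{proof}

\begin{lemma}\label{orth}
If $\Psi_k$ and $\Psi_k'$ are test waves in orthogonal frames, then the time-independent quantity $\langle\Psi_k,L\Psi_k'\rangle$ tends to zero.
\end{lemma}

\begin{proof}
This quantity equals $\langle U(t_k'-t_k)\psi_k,L\psi_k'\rangle$. By \eqref{test}, \eqref{disp} and symmetry, it is bounded by a constant times
\[
\min\big(R_k/R_k',\ R_k'/R_k,\ R_k^2/|t_k-t_k'|\big).
\]
It remains to consider subsequences along which $R_k\approx R_k'$, the ratio $(t_k-t_k')/(R_k')^2$ converges to some $\tau$, and $\operatorname{dist}(x_k,x_k')/R_k\to\infty$. Any limit of $\Psi_k$ in the second frame is a free Euclidean wave, bounded in $\dot H^1$, that vanishes at time $\tau$. So it vanishes at time $0$, and the claim follows.
\end{proof}

\section{Proof of Proposition \ref{Key}}\label{keysec}

Let $J$ be a positive integer, and suppose that no $\eps_0$ works for $\Lambda=J^{1/z}$. After shortening the intervals, we obtain $H^1$ solutions $u_k$ on compact intervals $I^k$ such that
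\[
\sup_t\|u_k(t)\|_{\HH^s}\leq A,\qquad\|u_k\|_{Z(I^k)}^z=J,\qquad\sup_m\|u_k\|_{L^2_tL^q_x(I^k_m)}\to0.
\]
It suffices to show that this forces $J\leq C(A)$. In this section the positive constants $c,C$ may depend on $A$, but not on $J$. We divide $I^k$ into consecutive intervals $I^{k,j}$, $1\leq j\leq J$, with $\|u_k\|_{Z(I^{k,j})}=1$.

\subsection{Each interval contains a bubble}
Fix $j$, take $k$ large, and write $u=u_k$. By \eqref{persist}, $\|u\|_{\ell^P\Sigma^1(I^{k,j})}\leq C$. Since $z=P+2$, \eqref{emb} gives
\[
1=\sum_m\|u\|^z_{Z(I^{k,j}_m)}\leq C\sup_m\|u\|^2_{Z(I^{k,j}_m)}.
\]
So there is an interval $I'=I^{k,j}_m$ with $\|u\|_{Z(I')}\geq c$. Let $\theta=\int_{I'}\|u\|_q^2\,dt$. Then $\theta\leq C|I'|$, and $\theta\to0$ as $k\to\infty$. Since $\int_{I'}\|u\|_q^z\,dt\leq C\theta$, we get $\|u\|_{L^z_tL^\zeta_x(I')}\geq c$.

Note that $z(1-q/\zeta)=a$. Hence, for $K>0$,
\[
\int_{I'}\|\min(|u|,K)\|_\zeta^z\,dt\leq K^a\int_{I'}\|u\|_q^{z-a}\,dt\leq CK^a\theta.
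\]
Choose $K^a=c'/\theta$ with $c'=c'(A)$ small, and let $f=(|u|-K)_+$. By interpolation and \eqref{emb},
\[
c\leq\|f\|_{L^z_tL^\zeta_x(I')}\leq\|u\|^{P/z}_{L^P_tL^{\zeta(P)}_x(I')}\|f\|^{2/z}_{L^\infty_tL^q_x(I')}\leq C\|f\|^{2/z}_{L^\infty_tL^q_x(I')}.
\]
Thus $\|f(t_k^j)\|_q\geq c$ for some $t_k^j\in I'$. At this time $\|f\|_2^2\leq K^{-a}\|u\|_q^q\leq C\theta$. Also, by \eqref{hilo} and $K\geq1$,
\[
\|\nabla f\|_2\leq\|\nabla u^\hi\|_2+\|\nabla u^\lo\|_q\,|\{|u|>K\}|^{1/d}\leq C.
\]
Lemma \ref{refined} provides a ball $B(x_k^j,R_k^j)$ on which the $L^2$ norm of $f(t_k^j)$ is at least $cR_k^j$. It follows that $(R_k^j)^2\leq C\theta\leq C|I'|$. In particular $(R_k^j,t_k^j,x_k^j)_k$ is a frame. Since $f\leq|u|$, \eqref{holder} shows that
\begin{equation}\label{bubble}
\|u_k(t)\|_{L^2(B(x_k^j,R_k^j))}\geq cR_k^j
\end{equation}
for all $t$ in a subinterval of $I^{k,j}$ that contains $t_k^j$ and has length $c(R_k^j)^2$.

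After passing to a subsequence, any two of these $J$ frames are equivalent or orthogonal. We select one frame in each equivalence class and apply Lemma \ref{limit} to it, along a further subsequence. The limit interval is nondegenerate because $|I^k|\geq c(R^j_k)^2$.

\subsection{The size of an equivalence class}
Let $v$ be the Euclidean solution attached to a class. We rescale \eqref{bubble} in the selected frame and pass to the limit. For each $j$ in the class we obtain a ball $B_j\subset\R^d$ of some radius $r_j\in(0,\infty)$, and a time interval of length $cr_j^2$ on which $\|v(\tau)\|_{L^2(B_j)}\geq cr_j$. These time intervals have disjoint interiors.

By H\"older's inequality, $\|v(\tau)\|_\zeta\geq cr_j^{-2/z}$ on the $j$th interval. So each of them contributes at least $c$ to $\|v\|^z_{L^z_\tau L^\zeta_y}$. By Theorem \ref{EuclThm}, the class has at most $C$ elements.

\subsection{The number of equivalence classes}
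For each class, \eqref{bubble} and Sobolev's inequality give $\|\nabla v(0)\|_2\geq c$. By conservation of the Euclidean energy, $\|\nabla v(\tau)\|_2\geq c$ for all $\tau$, and hence $\|\nabla v_*\|_2\geq c$. Choose $\psi\in C_0^\infty(\R^d)$ with $\|\nabla\psi\|_2=1$ and $|\langle\nabla v_*,\nabla\psi\rangle|\geq c$.

By Lemma \ref{orth}, the test waves $\Psi_k(T_k)$ of the different classes are asymptotically orthonormal in $\HH^1$. By Lemma \ref{limit} (ii), for large $k$ the $\HH^1$ inner product of each of them with $u_k^\hi(T_k)$ has modulus at least $c$. Since $\|u_k^\hi(T_k)\|_{\HH^1}\leq A$, Bessel's inequality shows that there are at most $C$ classes.

Therefore $J\leq C$, which proves Proposition \ref{Key}.\qed

\section{Proof of Proposition \ref{Sharp}}\label{sharp}

On $\H^3$ we have $\rho=1$. Write a radial function as $f=y(r)/\sinh r$, with $y$ odd on $\R$. Up to a constant, $f\mapsto y$ preserves the $L^2$ norm, and it conjugates $L$ to $-\partial_r^2$. Thus
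\begin{equation}\label{oned}
\|f\|_{\HH^s}\lesssim\min\big(\|y\|_{\dot H^s(\R)},\|y'\|_{L^2(\R)}\big).
\end{equation}
Suppose that $|y^{(n)}(r)|\lesssim(1+|r|)^{\beta-n}$ for $n\leq2$. The part of $y$ supported in $|r|\approx2^j$ then has $\dot H^s$ norm $O(2^{j(\beta+1/2-s)})$. Hence $f\in\HH^s$ whenever $s\in[1,3/2)$ and $s>\beta+1/2$. This justifies the example in the introduction.

The function $Q=y/\sinh r$ solves $LQ+Q^5=0$ if
\[
y(r)=\delta r+\int_0^r(r-t)\frac{y(t)^5}{\sinh^4t}\,dt.
\]
For small $\delta>0$ this equation has a solution with $\delta r\leq y\leq2\delta r$, by contraction in the norm $\sup_r|y(r)|/r$. Then $y=cr+y_1$, where $c>0$, $y_1$ is bounded, and $y_1'$ decays exponentially. This gives the required solution $e^{-it}Q$.

Let $\chi\in C_0^\infty(\R)$ be even and equal to $1$ on $[-1,1]$. For $R\geq1$ let $\phi_R=\chi(r/R)Q\in H^1$. The $\dot H^{3/2}$ norm of $r\chi(r/R)$ is independent of $R$, and $(y_1\chi(\cdot/R))'$ is bounded in $L^2$. By \eqref{oned}, $\sup_R\|\phi_R\|_{\HH^{3/2}}<\infty$. A direct computation also gives $\|L\phi_R+F(\phi_R)\|_2\lesssim R^{-1/2}$.

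Let $u_R$ be the solution of \eqref{eq} with data $\phi_R$, and suppose that $\|u_R\|_{L^z_tL^\zeta_x}\leq C$ uniformly in $R$. The difference $w=u_R-\phi_R$ has zero data and solves
\[
i\partial_tw=Lw+\big(F(u_R)-F(\phi_R)\big)+\big(L\phi_R+F(\phi_R)\big).
\]
Fix $T$. Divide $[0,T]$ into $C(T)$ intervals on which $u_R$ and $\phi_R$ are small in $L^z_tL^\zeta_x$. The Strichartz estimates then give $\sup_{[0,T]}\|w\|_2\leq C(T)R^{-1/2}$. Letting $R\to\infty$ and using Fatou's lemma, we get $T^{1/z}\|Q\|_\zeta\leq C$. This is impossible for large $T$.\qed

\begin{thebibliography}{99}

\bibitem{AMPVZ} J.-P. Anker, S. Meda, V. Pierfelice, M. Vallarino, and H.-W. Zhang, Schr\"odinger equation on noncompact symmetric spaces, J. Differential Equations {\bf 356} (2023); arXiv:2104.00265.

\bibitem{APV} J.-P. Anker, V. Pierfelice, and M. Vallarino, Schr\"odinger equations on Damek--Ricci spaces, Comm. Partial Differential Equations {\bf 36} (2011), 976--997.

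\bibitem{B} J. Bourgain, Global wellposedness of defocusing critical nonlinear Schr\"odinger equation in the radial case, J. Amer. Math. Soc. {\bf 12} (1999), 145--171.

\bibitem{Ca} T. Cazenave, Semilinear Schr\"odinger Equations, Courant Lecture Notes 10, Amer. Math. Soc., 2003.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao, Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$, Ann. of Math. {\bf 167} (2008), 767--865.

\bibitem{Fo} D. Foschi, Inhomogeneous Strichartz estimates, J. Hyperbolic Differ. Equ. {\bf 2} (2005), 1--24.

\bibitem{GV} J. Ginibre and G. Velo, Scattering theory in the energy space for a class of nonlinear Schr\"odinger equations, J. Math. Pures Appl. {\bf 64} (1985), 363--401.

\bibitem{IPS} A. D. Ionescu, B. Pausader, and G. Staffilani, On the global well-posedness of energy-critical Schr\"odinger equations in curved spaces, Anal. PDE {\bf 5} (2012), 705--746.

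\bibitem{IS} A. D. Ionescu and G. Staffilani, Semilinear Schr\"odinger flows on hyperbolic spaces: scattering in $H^1$, Math. Ann. {\bf 345} (2009), 133--158.

\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, Amer. J. Math. {\bf 120} (1998), 955--980.

\bibitem{KM} C. E. Kenig and F. Merle, Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case, Invent. Math. {\bf 166} (2006), 645--675.

\bibitem{KMV} R. Killip, J. Murphy, and M. Visan, Almost sure scattering for the energy-critical NLS with radial data below $H^1(\R^4)$, Comm. Partial Differential Equations {\bf 44} (2019), 51--71.

\bibitem{Kw} B. Kwak, Global well-posedness of the energy-critical nonlinear Schr\"odinger equations on $\mathbb T^d$, arXiv:2411.18163.

\bibitem{MS} G. Mancini and K. Sandeep, On a semilinear elliptic equation in $\H^n$, Ann. Sc. Norm. Super. Pisa Cl. Sci. {\bf 7} (2008), 635--671.

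\bibitem{Oz} T. Ozawa, Remarks on proofs of conservation laws for nonlinear Schr\"odinger equations, Calc. Var. Partial Differential Equations {\bf 25} (2006), 403--408.

\bibitem{RV} E. Ryckman and M. Visan, Global well-posedness and scattering for the defocusing energy-critical nonlinear Schr\"odinger equation in $\R^{1+4}$, Amer. J. Math. {\bf 129} (2007), 1--60.

\bibitem{SS} R. Shen and G. Staffilani, A semi-linear shifted wave equation on the hyperbolic spaces with application on a quintic wave equation on $\R^2$, Trans. Amer. Math. Soc. {\bf 368} (2016), 2809--2864.

\bibitem{Tr} H. Triebel, Theory of Function Spaces II, Birkh\"auser, 1992.

\bibitem{V} M. Visan, The defocusing energy-critical nonlinear Schr\"odinger equation in higher dimensions, Duke Math. J. {\bf 138} (2007), 281--374.

\bibitem{ZZZ} S. Zhang, J. Zheng, and Y. Zheng, Global well-posedness and scattering of energy-critical defocusing nonlinear Schr\"odinger equation on high-dimensional hyperbolic spaces, arXiv:2610.37077.

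\end{thebibliography}
\end{document}
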